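# Local density on arbitrary sets for the two-dimensional one-component plasma

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ planar Coulomb charges in an external potential, at any positive temperature. Bauerschmidt, Bourgade, Nikula and Yau showed that the equilibrium measure predicts the number of charges in mesoscopic disks in the bulk, and later work reached large microscopic disks. We remove all conditions on scale and shape. If the equilibrium density is continuous and positive, the prediction holds for every Borel set in the bulk whose predicted number of charges $M$ is large, with failure probability exponentially small in $M$. Both the condition on $M$ and the speed are optimal, because on thin sets we obtain a Poisson limit and Poisson large deviations. We also prove that the one-point function converges pointwise and that all correlation functions factorize at large microscopic distances. The relative errors are logarithmic.

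## 1. Introduction and results

**1.1. One-component plasma.** Let $V:\mathbb C\to\mathbb R\cup\{+\infty\}$ and $\beta>0$. The one-component plasma is the probability measure on $\mathbb C^N$ with density
$$
p_N(z)=\frac1{Z_N}\prod_{i<j}|z_i-z_j|^{2\beta}\prod_j e^{-\beta NV(z_j)} .
$$
This is the normalization of [6], in which $\beta=1$ is determinantal. The correlation functions are defined at every point by
$$
\rho_N^{(k)}(z_1,\dots,z_k)=\frac{N!}{(N-k)!}\int p_N(z)\,dz_{k+1}\cdots dz_N .
$$

We assume that $V$ is lower semicontinuous, is finite on a set of positive capacity, and satisfies $V(z)-(2+\varepsilon)\log|z|\to\infty$ at infinity for some $\varepsilon>0$. Write $U^\mu(z)=-\int\log|z-w|\,\mu(dw)$. The equilibrium measure $\mu_V$ is the probability measure minimizing $\int(U^\mu+V)\,d\mu$. Its support $S_V$ is compact. As in [6], we assume that $V$ is $C^{1,1}$ on a neighbourhood of $S_V$.

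We use the following standard facts [6, Section 2], [17]. The measure $\mu_V$ has a bounded density $\varrho$, equal to $\Delta V/4\pi$ in the interior of $S_V$. We fix a bounded Borel version that vanishes off $S_V$. For a suitable constant $F_V$, the function
$$
\zeta_V=U^{\mu_V}+\tfrac12V-F_V
$$
is nonnegative quasi-everywhere and vanishes quasi-everywhere on $S_V$. Near $S_V$ it is continuous and has bounded Laplacian, so there both properties hold at every point.

**1.2. Results.** The main theorem of [6] compares $\frac1N\sum_jf(z_j)$ with $\int f\,d\mu_V$ for $C^2$ functions on a bulk disk of radius $N^{-s}$, $s<\frac12$. Armstrong and Serfaty [5] reached large multiples of $N^{-1/2}$. These results give no asymptotics for a set that has large measure but is narrow or fragmented on the scale $N^{-1/2}$. Indeed, a lattice has the correct density in large disks and yet misses entire strips. We show that at positive temperature only the measure of the set matters.

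Fix $\alpha,\beta_0>0$. For $R\ge1$ put
$$
[f]_{z,R}=N\int_{|w-z|<R/\sqrt N}|f(w)|\,dw,\qquad
S_{N,R}=\Big\{z:\ \varrho(z)\ge\alpha,\ \ [\varrho-\varrho(z)]_{z,R}\le\frac1R\Big\}.
$$
The set $S_{N,R}$ decreases in $R$ and plays the role of the bulk.

- For fixed $R$, every Lebesgue point with $\varrho(z)\ge\alpha$ lies in $S_{N,R}$ once $N$ is large.
- Suppose that $\Delta V$ is continuous and at least $4\pi\alpha$ on $S_V$. For fixed $R$ and large $N$, the set $S_{N,R}$ contains all $z\in S_V$ with $\operatorname{dist}(z,\partial S_V)\ge R/\sqrt N$.
- If $\Delta V$ is also $\gamma$-Hölder, the last statement holds for all $R\le cN^{\gamma/8}$.

**Theorem 1.1.** *There is $C=C(V,\alpha,\beta_0)$ such that the following holds for $\beta\ge\beta_0$ and $R\ge e^{C\beta}$. Let $f\not\equiv0$ be any bounded real Borel function vanishing outside $S_{N,R}$, and set $M=N\int|f|\,d\mu_V/\sup|f|$. Then*
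$$
\Big|\frac1N\sum_{j=1}^Nf(z_j)-\int f\,d\mu_V\Big|\le\frac{C\beta}{\log R}\int|f|\,d\mu_V
$$
*with probability at least $1-2e^{-M/R}$.*

The function $f$ may depend on $N$ in any way. For example, fix $\beta$, let $\Delta V$ be continuous and positive on $S_V$, and write $\#E$ for the number of particles in $E$. For every $\varepsilon>0$ there is $R$ such that, for large $N$,
$$
\mathbb P\Big(\Big|\frac{\#E}{N\mu_V(E)}-1\Big|>\varepsilon\Big)\le2e^{-N\mu_V(E)/R}\tag{1.1}
$$
for **every** Borel set $E\subset S_V$ of positive measure at distance at least $R/\sqrt N$ from $\partial S_V$.

The second result identifies the density at a single point.

**Theorem 1.2.** *Fix $k\ge1$. Let $\beta\ge\beta_0$ and $R\ge e^{C\beta}$. If $z_1,\dots,z_k\in S_{N,R}$ have mutual distances at least $R/\sqrt N$, then*
$$
\rho_N^{(k)}(z_1,\dots,z_k)=\Big(1+O\Big(\frac\beta{\log R}\Big)\Big)\prod_{j=1}^kN\varrho(z_j).
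$$
*The constants depend only on $V,\alpha,\beta_0,k$.*

Thus, with no assumption beyond those of [6], $\rho_N^{(1)}(z)/N\to\varrho(z)$ for every $\beta>0$ at every Lebesgue point with $\varrho(z)>0$. This identifies the bulk scaling limit of the one-point function, whose uniqueness is left open in [4]. If $\Delta V$ is positive and Hölder continuous, the relative error is $O(\beta/\log N)$ on compact subsets of the interior of $S_V$. Convergence then holds throughout the range $\beta_0\le\beta=o(\log N)$.

The third result gives the Laplace functional of any bounded function that is locally small in $L^1$.

**Theorem 1.3.** *Fix $\Lambda\ge1$. Let $\beta\ge\beta_0$ and $R\ge e^{C\beta}$. Let $f$ be a real Borel function vanishing outside $S_{N,R}$, with $|f|\le\Lambda$ and $\sup_z[f]_{z,R}\le1/R$. Then*
$$
\log\mathbb E\,e^{\sum_jf(z_j)}=N\int(e^f-1)\,d\mu_V+O\Big(\frac\beta{\log R}\Big)N\int|f|\,d\mu_V .
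$$
*The constants depend only on $V,\alpha,\beta_0,\Lambda$.*

To apply this, fix $\beta$ and take Borel sets $E_N\subset S_{N,R_N}$ with $R_N\to\infty$. Suppose they are *thin*, meaning that $\sup_z[\mathbf 1_{E_N}]_{z,1}\to0$. A tube of width $o(N^{-1/2})$ around a smooth curve is an example. Put $M_N=N\mu_V(E_N)$. Letting $R\to\infty$ slowly in Theorem 1.3 gives
$$
\log\mathbb E\,e^{t\,\#E_N}=(e^t-1+o(1))M_N\qquad(t\in\mathbb R).
$$
If $M_N\to M<\infty$, then $\#E_N$ converges to a Poisson variable of mean $M$. If $M_N\to\infty$, the Gärtner–Ellis theorem gives a large deviation principle for $\#E_N/M_N$, with speed $M_N$ and rate function $x\log x-x+1$. So, at every temperature, the local law needs $N\mu_V(E)\to\infty$, and the speed in (1.1) is optimal.

The distance to the boundary cannot be dropped from Theorem 1.2, as the edge profile of the Ginibre ensemble shows. We do not claim that the error $\beta/\log R$ is optimal. The harmonic approximation around the triangular lattice (see [1]) suggests an error $R^{-c/\beta}$ at low temperature, and we prove neither an upper nor a lower bound of that form. For smooth $f$ the errors are much smaller; Remark 2.5 recovers the bounds of [6] for bump functions.

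**1.3. Strategy.** All three theorems follow from a pointwise estimate for the density of a tilted plasma. Its proof has three parts.

First, we bound the oscillation of the electric potential by Lagrange interpolation. The bound survives any tilt that changes by a bounded amount when one particle moves. Tilting by the square root of a local energy then gives exponential moments of that energy.

Second, we translate the particles near a given point by $t$, and let the displacement die out over $R$ interparticle spacings. The map preserves area up to third order in $t$ and costs $O(\beta|t|^2/\log R)$, even for complex $t$. Expected linear statistics are therefore analytic under translation on the scale $\ell=(\log R/\beta)^{1/2}$.

Third, a change of variables shows that the density averaged over the scale $\ell$ is correct up to $O(\ell^{-2})$. Analyticity carries this estimate down to a point.

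**1.4. Related results.** Mesoscopic local laws were proved in [6] and independently in [12], and microscopic ones in [5]. Bounded fluctuations and central limit theorems for smooth statistics are in [7, 15, 18]. Upper bounds on the one-point function for all $\beta$ appear in [4, 19], and its equicontinuity is studied in [4]. For $\beta=1$ its convergence follows from Bergman kernel asymptotics [8]. Boursier and Leblé [9] recently established the existence of a fluid phase. Our results do not depend on the phase.

The closest earlier work is due to Leblé [13, 14]. He adapted the arguments of Mermin and of Fröhlich and Pfister [10] to the plasma, using area-preserving localized translations. For a uniform background on a disk he proved hyperuniformity, and translation invariance of the bulk limit points. The latter is a qualitative counterpart, for that model, of the case $k=1$ of Theorem 1.2.

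We take the localized translations from [13], and the idea of a complex deformation from McBryan and Spencer [16]. Lemma 2.3 is a version of Thoma's isotropic averaging [19]. The exchange identity for Lagrange polynomials is due to Ameur [2], and Lagrange polynomials were combined with peak polynomials in [3]. Section 3 is a form of the transport method of [7, 15, 18], whose infinitesimal version is the loop equation used in [6].

**1.5. Outline of the paper.** Section 2 contains the a priori estimates, and Section 3 the change of variables. Section 4 finds the density when the background is locally constant. Section 5 reduces the three theorems to that case.

**1.6. Notation.** We write $B(x,r)$ for an open disk, $B_r=B(0,r)$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. Integrals without a measure are Lebesgue integrals, and densities are identified with measures. For a random variable, $\|\cdot\|_2$ is the $L^2$ norm. We fix a smooth radial $\eta:\mathbb C\to[0,1]$ with compact support in $B_1$ and equal to $1$ on $B_{1/2}$.

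In Sections 2–4 lengths are in microscopic units. There the constants $C,c>0$ depend only on a parameter $A\ge2$, and $R$ is large in terms of $A$.

## 2. A priori estimates

**Definition 2.1.** A *gas* is a probability density on $\mathbb C^n$, $n\ge2$, of the form
$$
p(X)=\frac1Z\prod_{i<j}|x_i-x_j|^{2\beta}\exp\Big(2\beta\sum_j(U^\mu-\zeta)(x_j)+\beta G(X)\Big),
$$
where $\beta\ge1/A$ and, for some $L\ge\max(10,\sqrt n/A)$ and $\kappa\ge1$:

1. $\mu:\mathbb C\to[0,A]$ has compact support and integral $n$;
2. $\zeta:\mathbb C\to[0,\infty]$ is Borel, and $A|x|^2-\zeta(x)$ is subharmonic on $B_{2L}$;
3. $G$ is a real symmetric Borel function that changes by at most $\kappa$ when one particle is moved, however far.

We denote its correlation functions by $\rho^{(k)}$, and write $p_j(y)$ for $p(X)$ with $x_j$ replaced by $y$. Set
$$
\nu=\sum_j\delta_{x_j}-\mu,\qquad h=U^\nu,\qquad\Omega(x,y)=1+|h(x)-h(y)|^2 .
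$$
If $\phi\in C^2$ is bounded and $\Delta\phi$ has compact support, then $\phi+\frac1{2\pi}U^{\Delta\phi}$ is constant by Liouville's theorem. Since $\nu(\mathbb C)=0$, it follows that
$$
\int\Delta\phi=0,\qquad\int\phi\,d\nu=-\frac1{2\pi}\int h\,\Delta\phi.\tag{2.1}
$$

**Proposition 2.2.** *Suppose that $4R\le L$, and that $\mu\ge1/A$ and $\zeta\le A$ on $B_{4R}$. Let $W>0$ be a function on $\mathbb C^2$ that changes by at most a factor $C$ when either argument moves by at most $1$. Then, for $1\le r\le2R$,*
$$
\Big\|\iint_{B_r^2}W\,\Omega\Big\|_2\le C\iint_{B_r^2}W(x,y)\big(\kappa+\log\langle x-y\rangle\big)^2 .
$$

**2.1. Overcrowding.** Tile the plane by unit squares $Q$ with centres $c_Q$, and let $n_Q$ be the number of particles in $Q$.

**Lemma 2.3.** *For every gas and all $a,b\in B_L$,*
$$
\Sigma:=\sum_Q\langle c_Q-a\rangle^{-4}\,\mathbb E\,n_Q^2\le e^{C\kappa},\qquad
\rho^{(1)}(a)+\rho^{(2)}(a,b)\le e^{C\beta\kappa}.
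$$

*Proof.* Let $|x_j|\le2L-2$ and $i\ne j$. The function $U^\mu(y)-\zeta(y)+3A|y-x_j|^2$ is subharmonic on $B_{2L}$. Hence, on $B(x_j,1)$, both $p_j(y)$ and $p_j(y)|y-x_i|^{-2\beta}$ agree with nonnegative subharmonic functions up to factors $e^{\pm C\beta\kappa}$. Averaging the first over this disk gives
$$
p(X)\le e^{C\beta\kappa}\int_{B(x_j,1)}p_j(y)\,dy.\tag{2.2}
$$
If $|x_i-x_j|\le\varepsilon\le\frac14$, averaging the second over $\frac12<|y-x_j|<1$ gives
$$
p(X)\le(e^{C\kappa}\varepsilon^2)^\beta\int_{B(x_i,2)}p_j(y)\,dy .
$$
The right side does not depend on $x_j$. So, for $Q\subset B_{2L-3}$,
$$
\mathbb P(x_i\in Q,\ |x_j-x_i|\le\varepsilon)\le\pi\varepsilon^2(e^{C\kappa}\varepsilon^2)^\beta\,\mathbb P(x_i\in Q,\ |x_j-x_i|\le2).
$$

Cut $Q$ into $l^2$ equal squares, $l\ge6$, and take $\varepsilon=\sqrt2/l$. By Cauchy–Schwarz, at least $n_Q^2/l^2-n_Q$ ordered pairs of particles share a small square. Therefore
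$$
\mathbb E\,n_Q^2\le l^2\,\mathbb E\,n_Q+C(e^{C\kappa}l^{-2})^\beta\sum_{|c_{Q'}-c_Q|\le4}\mathbb E\,n_{Q'}^2 .
$$
The squares not contained in $B_{2L-3}$ contribute at most $Cn^2L^{-4}\le C$ to $\Sigma$. Summing, we obtain
$$
\Sigma\le C+Cl^2\Sigma^{1/2}+C(e^{C\kappa}l^{-2})^\beta\,\Sigma .
$$
Since $\beta\ge1/A$, some $l\le e^{C'\kappa}$ makes the last coefficient at most $\frac12$. As $\Sigma\le n^2$ is finite, the first claim follows. The second follows from the first by applying (2.2) in one or two variables. ∎

**2.2. Peak polynomials.** Put $d=4+4A$, and define $r_*$ by $\pi r_*^2=Ad$.

**Lemma 2.4.** *If $\mu\ge1/A$ on $B(a,r_*)$, there is a polynomial $q$ of degree less than $n$ such that*
$$
|q(a)|e^{U^\mu(a)}=1,\qquad|q(x)|e^{U^\mu(x)}\le C\langle x-a\rangle^{3-d}\quad(x\in\mathbb C).
$$

*Proof.* We use Hörmander's theorem [11, Theorem 4.4.2]: if $\Phi$ is subharmonic on $\mathbb C$ and $\int|\gamma|^2e^{-\Phi}<\infty$, then $\bar\partial v=\gamma$ has a solution with $\int|v|^2e^{-\Phi}\langle x\rangle^{-4}\le\int|\gamma|^2e^{-\Phi}$.

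Take $a=0$. Let $\mu_0=A^{-1}\mathbf 1_{B_{r_*}}$ and $\phi=-U^{\mu-\mu_0}$. Then $0\le\Delta\phi\le2\pi A$ and $U^{\mu_0}=-d\log\langle x\rangle+O(1)$. On any unit disk we can write $\phi=\operatorname{Re}F+O(1)$ with $F$ holomorphic, by subtracting the potential of the mass in that disk.

With this $F$ for $B_1$, apply the theorem to $\gamma=e^F\bar\partial\eta$ and $\Phi=2\phi+2\log|x|$. Here $\int|\gamma|^2e^{-\Phi}\le C$. The solution $v$ is holomorphic near $0$, and the singular weight forces $v(0)=0$. Thus $q=\eta e^F-v$ is entire, with
$$
|q(0)|e^{-\phi(0)}\ge c,\qquad\int|q|^2e^{-2\phi}\langle x\rangle^{-6}\le C .
$$
The mean value inequality on unit disks gives $|q|e^{-\phi}\le C\langle x\rangle^3$, that is, $|q|e^{U^\mu}\le C\langle x\rangle^{3-d}$. Since $U^\mu=-n\log|x|+o(1)$ at infinity, $q$ is a polynomial of degree at most $n+3-d<n$. It remains to normalize $q$ at $0$. ∎

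**2.3. Proof of Proposition 2.2.** Let $a,b\in B_{2R}$, $x\in B(a,1)$ and $y\in B(b,1)$. Write
$$
\Pi(z)=\prod_j(z-x_j),\qquad h_j(z)=h(z)+\log|z-x_j| .
$$
Thus $h=-\log|\Pi|-U^\mu$, and $h_j$ is the potential with particle $j$ removed. Let $q$ be the polynomial of Lemma 2.4 at the point $x$. Lagrange's formula reads
$$
\frac{q(x)}{\Pi(x)}=\sum_j\frac{q(x_j)}{\Pi'(x_j)(x-x_j)} .
$$
Taking absolute values and multiplying by $e^{-h(y)}=|y-x_j|e^{-h_j(y)}$, we get
$$
e^{h(x)-h(y)}\le C\sum_j\langle x_j-x\rangle^{3-d}\,\frac{|y-x_j|}{|x-x_j|}\,e^{h_j(x_j)-h_j(y)} .
$$
Use $|y-x_j|\le2\langle x-y\rangle\langle x_j-x\rangle$, raise to the power $s=1/A<1$, and integrate in $x$. Since $s(d-4)=4$,
$$
\int_{B(a,1)}e^{s(h(x)-h(y))}dx\le C\langle a-b\rangle^s\sum_j\langle x_j-a\rangle^{-4}e^{s(h_j(x_j)-h_j(y))}.\tag{2.3}
$$

As a function of $y$, the density $p_j(y)$ is proportional to $e^{-2\beta(h_j+\zeta)(y)+\beta G}$. Because $\zeta(x_j)\ge0$ and $\zeta(y)\le A$,
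$$
e^{h_j(x_j)-h_j(y)}\le e^{C\kappa}\big(p_j(y)/p(X)\big)^{1/(2\beta)} .
$$
Let $D=e^{C\beta\kappa}\ge\rho^{(1)}(y)$ be the bound of Lemma 2.3. Since $s/(2\beta)\le1$,
$$
e^{s(h_j(x_j)-h_j(y))}\le e^{C\kappa}\Big(1+\frac{p_j(y)}{D\,p(X)}\Big).
$$
Now $p_j(y)$ does not depend on $x_j$, so
$$
\mathbb E\sum_j\langle x_j-a\rangle^{-4}\frac{p_j(y)}{p(X)}\le\rho^{(1)}(y)\int\langle x\rangle^{-4}dx\le CD .
$$
Also $\mathbb E\sum_j\langle x_j-a\rangle^{-4}\le C\Sigma$. Insert these bounds in (2.3), integrate in $y$, and repeat with $a$ and $b$ exchanged. The result is
$$
\mathbb E\iint_{B(a,1)\times B(b,1)}e^{s|h(x)-h(y)|}\le e^{C\kappa}\langle a-b\rangle^s .
$$
Apply $t^4\le C(T^4+e^{s(t-T)})$ with $T=C(\kappa+\log\langle a-b\rangle)$, and then Cauchy–Schwarz. This gives
$$
\Big\|\iint_{B(a,1)\times B(b,1)}\Omega\Big\|_2\le C\big(\kappa+\log\langle a-b\rangle\big)^2 .
$$
Integrating against $W(a,b)$ over $B_r^2$ and using Minkowski's inequality proves the proposition. ∎

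**Remark 2.5.** In the setting of Proposition 2.2, let $\phi\in C^2_c(B_R)$ satisfy $R^2\|\Delta\phi\|_\infty\le1$, so that $|\phi|\le1$. For $G=s\sum_j\phi(x_j)$, the proposition and (2.1) give $|\mathbb E\int\phi\,d\nu|\le C(\log R+|s|)$. Integrating in $s$ bounds the Laplace transform. Hence, for $G=0$ and $y\ge0$,
$$
\mathbb P\Big(\Big|\int\phi\,d\nu\Big|\ge C\log R+y\Big)\le2e^{-c\beta y^2}.
$$
For rescaled bump functions, this contains both the local law and the rigidity estimate of [6].

## 3. Change of variables

We call a gas *$R$-flat* if

- $4R\le L$, and $G=\sum_jg(x_j)$ with $|g|\le A$;
- on $B_{4R}$, the density $\mu$ equals a constant $\bar\mu\ge1/A$, and $g=2\zeta$.

In this section and the next the gas is $R$-flat. In particular, Proposition 2.2 applies with $\kappa=2A$.

**Proposition 3.1.** *For real $\phi\in C_c^\infty(B_1)$ and $0<r\le R$, we have $\big\|\int\phi(x/r)\,\nu(dx)\big\|_2\le C_\phi$.*

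**3.1. Singular kernels.** Let $10\le r_0\le r\le R$. Let $\omega\ge0$ be bounded, with $\omega(x)\le4\omega(y)$ whenever $|x-y|\le r_0$. A *kernel of size $\omega$* is a symmetric complex function $K(x,y)$, smooth off the diagonal and zero on it, with the following two properties.

(a) $K(x,y)=0$ if $|x|,|y|\ge r$, and $K(x,\cdot)$ is harmonic on $\{|y|>r\}\setminus\{x\}$.

(b) For $0\le l\le4$,
$$
|\nabla^lK(x,y)|\le\begin{cases}\omega(x)|x-y|^{-l},&0<|x-y|\le r_0,\\ \|\omega\|_\infty r_0^{-l},&|x-y|>r_0.\end{cases}
$$

Our kernels come from difference quotients. For $u\in C_c^\infty(B_r;\mathbb C)$ set
$$
u^\sharp(x,y)=\frac{u(x)-u(y)}{x-y}=\int_0^1\Big(\partial u+\frac{\bar x-\bar y}{x-y}\,\bar\partial u\Big)\big(y+s(x-y)\big)\,ds .
$$
Suppose that $|\nabla^{l+1}u|\le\omega r_0^{-l}$ for $0\le l\le4$. Differentiating the integral shows that $u^\sharp$ is a kernel of size $C\omega$, and it is holomorphic in $y$ for $|y|>r$. If $\|\omega\|_\infty$ is small, the chain rule shows that $\log(1+u^\sharp)$ and its conjugate are also kernels of size $C\omega$.

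**Lemma 3.2.** *For a kernel $K$ of size $\omega$,*
$$
\Big|\iint K\,d\nu\,d\nu\Big|\le C\iint_{B_{2r}^2}\Big(\frac{\omega(x)}{\langle x-y\rangle^4}+\frac{\|\omega\|_\infty}{r_0^4}\Big)\Omega(x,y),\tag{3.1}
$$
*and, for almost every $x\in B_r$,*
$$
\Big|\int K(x,y)\,\nu(dy)\Big|\le C\|\omega\|_\infty\int_{B_{2r}}\big(\langle x-y\rangle^{-2}+r_0^{-2}\big)\Omega(x,y)\,dy.\tag{3.2}
$$

*Proof.* Apply (2.1) to a bump function equal to $1$ on $B(x,2)$ and supported in $B(x,3)$. Subtracting $h(x)$ from $h$, we get
$$
|\nu|(B(x,2))\le C\int_{B(x,3)}\Omega(x,y)^{1/2}dy.\tag{3.3}
$$
Write $K=K'+K''$ with $K'=\eta(x-y)K$. Then
$$
\iint|K'|\,d|\nu|\,d|\nu|\le C\int_{B_{r+2}}\omega(x)\,|\nu|(B(x,2))^2\,dx .
$$
By (3.3), this is bounded by the right side of (3.1).

The kernel $K''$ is smooth, with bounded derivatives up to order four. By (a), it is harmonic in each variable when that variable lies outside $\overline B_{r+1}$. Hence $\Gamma=\Delta_x\Delta_yK''$ is supported in $\overline B_{r+1}^{\,2}$, and by (2.1) its integral in either variable vanishes. Using (2.1) twice,
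$$
\iint K''\,d\nu\,d\nu=\frac1{4\pi^2}\iint\Gamma(x,y)h(x)h(y)=-\frac1{8\pi^2}\iint\Gamma(x,y)\big(h(x)-h(y)\big)^2 .
$$
By (b), $|\Gamma|\le C\omega(x)\langle x-y\rangle^{-4}+C\|\omega\|_\infty r_0^{-4}$. This proves (3.1).

For (3.2), bound the contribution of $K'$ by (3.3). That of $K''$ equals $-\frac1{2\pi}\int\Delta_yK''(x,y)(h(y)-h(x))\,dy$, and (b) applies again. ∎

**3.2. Transported density.** Let $u\in C_c^\infty(B_r;\mathbb C)$ with $\|Du\|_\infty\le\frac12$. Then $T=\mathrm{id}+u$ is a diffeomorphism of the plane that preserves $B_r$. Let it act on each particle, and put
$$
J=\det DT,\qquad\theta=\bar\mu(J-1),\qquad K=\log|1+u^\sharp|,\qquad w=\frac{p(TX)}{p(X)}\prod_jJ(x_j).
$$
Then $\int\theta=0$, and for integrable $F$,
$$
\mathbb E[F(TX)\,w]=\mathbb E F,\qquad\text{in particular }\ \mathbb E\,w=1.\tag{3.4}
$$

**Lemma 3.3.** *We have*
$$
\log w=2\beta\int h\theta+\beta\iint K\,d\nu\,d\nu+\mathcal R,\tag{3.5}
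$$
*where*
$$
\mathcal R=\sum_j\log J(x_j)-\beta\int\theta\,U^\theta+\beta\iint K(x,y)\theta(x)\theta(y)-2\beta\iint K(x,y)\theta(x)\,dx\,\nu(dy).
$$
*More generally, let $K$ be any kernel of size $\omega\le1$. Let $J$ be any complex function such that $J-1$ is supported in $B_r$, has integral zero, and satisfies $\tau:=\sup|J-1|\le\frac12$. Then, with $\theta=\bar\mu(J-1)$, the expression $\mathcal R$ obeys*
$$
|\mathcal R|\le C\beta\tau(1+\tau r^2)\iint_{B_{2r}^2}\big(\langle x-y\rangle^{-4}+\|\omega\|_\infty^2+r_0^{-4}\big)\Omega.\tag{3.6}
$$

*Proof.* Let $\mathcal H(X)=-\iint_{x\ne y}\log|x-y|\,d\nu\,d\nu$. The density $p$ is proportional to $e^{-\beta\mathcal H}\prod_je^{\beta(g-2\zeta)(x_j)}$. By flatness, $T$ does not change the product. Since $T$ pushes $\mu+\theta$ forward to $\mu$, it pushes $\nu-\theta$ forward to $\sum_j\delta_{Tx_j}-\mu$. Therefore
$$
\mathcal H(TX)=-\iint_{x\ne y}\big(\log|x-y|+K(x,y)\big)\,d(\nu-\theta)\,d(\nu-\theta).
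$$
Expanding gives (3.5).

We turn to (3.6). By (3.3), the first term of $\mathcal R$ is at most $C\tau\iint\langle x-y\rangle^{-4}\Omega$ in modulus, and $1\le A\beta$. The next two terms are $O(\beta\tau^2r^4)$. Here we use $|K|\le1$, and we use $\int\theta=0$ to replace $\log|x-y|$ by $\log(|x-y|/r)$. This suffices because $r^2\le C\iint_{B_{2r}^2}\langle x-y\rangle^{-4}$. For the last term use (3.2) and $2ab\le a^2+b^2$. ∎

**3.3. Proof of Proposition 3.1.** For $r\le C_\phi$ the claim follows from Lemma 2.3. For larger $r$, take $r_0=r$ and
$$
u(x)=\pm r^{-1}(\partial_i\phi)(x/r)\,e_i,
$$
where $e_1,e_2$ are the coordinate vectors. Then $J-1=\pm r^{-2}(\partial_i^2\phi)(x/r)$ exactly, and $K$ has size $C_\phi r^{-2}$. Let $I_i=r^{-2}\int h(x)(\partial_i^2\phi)(x/r)\,dx$. Lemmas 3.2 and 3.3 give
$$
\pm2\bar\mu I_i\le\beta^{-1}\log w_\pm+C_\phi r^{-2}\iint_{B_{2r}^2}\langle x-y\rangle^{-4}\Omega .
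$$
Since $\mathbb E\,w_\pm=1$, the positive part of $\log w_\pm$ is bounded in $L^2$. So is the last term, by Proposition 2.2. Hence $\|I_i\|_2\le C_\phi$. By (2.1), $\int\phi(x/r)\,d\nu=-(I_1+I_2)/2\pi$. ∎

## 4. Density of a flat gas

**Proposition 4.1.** *An $R$-flat gas satisfies $|\rho^{(1)}(0)-\bar\mu|\le C\beta/\log R$.*

The main step is the following continuation estimate.

**Proposition 4.2.** *Let $\phi$ be a bounded Borel function supported in $B_{\sqrt R}$, and let $e$ be a unit vector. The function $t\mapsto\mathbb E\int\phi(x-te)\,\nu(dx)$ extends holomorphically from $(-\log R,\log R)$ to the disk $|t|<\log R$. Its modulus there is at most*
$$
C\exp\Big(\frac{C\beta|t|^2}{\log R}\Big)\Big\|\int\phi\,d\nu\Big\|_2 .
$$

**4.1. Local energy.** In Sections 4.1–4.3 we take $r=R$ and $r_0=R^{9/10}$, and set
$$
\lambda(x)=\frac1{(r_0+|x|)\log R},\qquad W(x,y)=\frac{\lambda(x)^2}{\langle x-y\rangle^4}+r_0^{-5},\qquad\mathcal E=\iint_{B_{2R}^2}W\,\Omega .
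$$

**Lemma 4.3.** *For $0\le s\le R^{1/5}$, we have $\mathbb E\,e^{\beta s\mathcal E}\le2e^{C\beta s/\log R}$.*

*Proof.* We first show that $\mathcal N=\mathcal E^{1/2}$ depends weakly on each particle. For $z\in\mathbb C$ and $|v|\le4R$,
$$
\int_{B_{2R}}\log^2\frac{|x+v-z|}{|x-z|}\,dx\le CR|v| .
$$
Indeed, the region $|x-z|\le2|v|$ contributes at most $C|v|^2$, and elsewhere the integrand is at most $C|v|/|x-z|$. Consequently
$$
\iint_{B_{2R}^2}W(x,y)\log^2\frac{|y-z|}{|x-z|}\le CR\int_{B_{4R}}\big(r_0^{-2}\langle v\rangle^{-4}+r_0^{-5}\big)|v|\,dv\le CR^{-1/2}.
$$
By the triangle inequality in $L^2(W)$, moving one particle changes $\mathcal N$ by at most $\delta=CR^{-1/4}$.

For $b\ge0$, replacing $G$ by $G+b\mathcal N$ therefore gives a gas with the same $\mu$ and $\zeta$, and with $\kappa=2A+b\delta$. Denote its expectation by $\mathbb E_b$. We have
$$
\iint_{B_{2R}^2}W\,(1+\log\langle x-y\rangle)^2\le C\int_{B_{2R}}\lambda^2+CR^{-1/2}\log^2R\le\frac C{\log R}.
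$$
Proposition 2.2 thus yields
$$
\frac d{db}\log\mathbb E\,e^{\beta b\mathcal N}=\beta\,\mathbb E_b\mathcal N\le\frac{C\beta(1+b\delta)}{\sqrt{\log R}} .
$$
Put $m=C/\sqrt{\log R}$. Integration gives $\mathbb E\,e^{\beta b(\mathcal N-m)}\le e^{C\beta\delta b^2}$ for all $b\ge0$. Hence
$$
\mathbb P(\mathcal N\ge m+y)\le e^{-c\beta y^2/\delta}\qquad(y\ge0).
$$
The lemma follows, because $\mathcal E\le2m^2+2(\mathcal N-m)_+^2$ and $s\delta\le CR^{-1/20}$ is small. ∎

**4.2. Complex translations.** After a rotation we may assume $e=e_1$. Fix a smooth function $\vartheta$ equal to $1$ on $(-\infty,\frac9{10}]$ and to $0$ on $[\frac{19}{20},\infty)$. Define
$$
\Psi(x)=\vartheta\Big(\frac{\log|x|}{\log R}\Big)\operatorname{Im}x,\qquad
\psi=(\partial_2\Psi,-\partial_1\Psi),\qquad
\chi=\psi_2\,(\partial_2\psi_1,-\partial_1\psi_1).
$$
Both vector fields have compact support in $B_R$. On $B_{r_0}$ we have $\psi=e$ and $\chi=0$. Direct differentiation gives
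$$
\operatorname{div}\psi=0,\qquad\operatorname{div}\chi=-\det D\psi.\tag{4.1}
$$
Every term of $\psi_2$, and of each derivative of $\psi$, contains a derivative of $\vartheta$. So $|\psi_2|\le C/\log R$, and $|\nabla^l\psi|\le C|x|^{-l}/\log R$ for $1\le l\le6$. It follows that
$$
|\nabla^{l+1}\psi|\le C\lambda r_0^{-l},\qquad|\nabla^{l+1}\chi|\le C\lambda^2r_0^{-l}\qquad(0\le l\le4).\tag{4.2}
$$

Let $|t|\le4\log R$, so that $|t|\lambda\le4/r_0$. For real $t$, apply Section 3.2 to
$$
T_t=\mathrm{id}+t\psi+t^2\chi ,
$$
and call the resulting quantities $J_t,\theta_t,K_t,w_t$. The first two are polynomials in $t$, and
$$
K_t=\tfrac12\log\big(1+t\psi^\sharp+t^2\chi^\sharp\big)+\tfrac12\log\big(1+t\,\overline{\psi^\sharp}+t^2\,\overline{\chi^\sharp}\big).
$$
These expressions define $J_t,\theta_t,K_t$ for complex $t$, and then (3.5) defines $\log w_t$. For each configuration of distinct points, $\log w_t$ is holomorphic in $t$.

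**Lemma 4.4.** *There is a real random variable $Y$ such that, for all complex $t$ with $|t|\le4\log R$,*
$$
|\log w_t-tY|\le C\beta|t|^2\mathcal E .
$$

*Proof.* Set $Y=\beta\iint\operatorname{Re}\psi^\sharp\,d\nu\,d\nu$. For $|y|>R$, the first term of $K_t$ is holomorphic in $y$ and the second is antiholomorphic. By (4.2) and the chain rule, $K_t$ is a kernel of size $C|t|\lambda\le C/r_0$, and $K_t-t\operatorname{Re}\psi^\sharp$ is a kernel of size $C|t|^2\lambda^2$. So (3.1) gives
$$
\Big|\beta\iint K_t\,d\nu\,d\nu-tY\Big|\le C\beta|t|^2\mathcal E .
$$

By (4.1),
$$
J_t-1=\det(tD\psi+t^2D\chi)-t^2\det D\psi=O(|t|^3\lambda^3).
$$
Hence $\tau=\sup|J_t-1|$ satisfies $\tau\le C|t|^2r_0^{-3}$ and $\tau R^2\le1$. The polynomial $\int\theta_t$ vanishes for small real $t$, and therefore for all $t$. Subtracting from $h$ its mean over $B_R$, we obtain $|\int h\theta_t|\le C\tau R^{-2}\iint_{B_R^2}\Omega$. Together with (3.6), this gives
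$$
2\beta\Big|\int h\theta_t\Big|+|\mathcal R|\le C\beta|t|^2r_0^{-3}\iint_{B_{2R}^2}\big(\langle x-y\rangle^{-4}+r_0^{-2}\big)\Omega .
$$
The right side is at most $C\beta|t|^2\mathcal E$, since $r_0^{-3}\le\lambda^2$ on $B_{2R}$. ∎

**4.3. Proof of Proposition 4.2.** Let $F=\int\phi\,d\nu$. For real $t$, the map $T_t-te$ is a bijection that fixes every point of $B_{r_0}$. Hence $\phi(T_tx-te)=\phi(x)$ for all $x$. Since $\mu$ is constant on $B_{4R}$, (3.4) gives
$$
\mathbb E\int\phi(x-te)\,\nu(dx)=\mathbb E[Fw_t].
$$
For complex $t$ with $|t|<\log R$, apply Lemma 4.4 at $t$ and at $4\operatorname{Re}t$:
$$
|w_t|^2\le e^{2Y\operatorname{Re}t+C\beta|t|^2\mathcal E}\le w_{4\operatorname{Re}t}^{1/2}\,e^{C'\beta|t|^2\mathcal E}.
$$
We have $\mathbb E\,w_{4\operatorname{Re}t}=1$ and $2C'|t|^2\le R^{1/5}$. Cauchy–Schwarz and Lemma 4.3 therefore give
$$
\mathbb E|w_t|^2\le Ce^{C\beta|t|^2/\log R}.
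$$
This proves the stated bound for $\mathbb E[Fw_t]$. That function is holomorphic by Cauchy's formula and Fubini's theorem. ∎

**4.4. Proof of Proposition 4.1.** Let $\ell=(\log R/\beta)^{1/2}$. Since $\beta\ge1/A$ and $R$ is large, $2\ell<\log R$. Fix a real $\varphi\in C_c^\infty(B_{1/2})$ with integral $1$ and vanishing moments of orders $1$ and $2$. For $0<r\le\ell$ put
$$
\varphi_r=r^{-2}\varphi(\cdot/r),\qquad m(r)=\mathbb E\int\varphi_r*\varphi_r\,d\nu .
$$
By flatness, $p$ is continuous in $x_1\in B_{4R}$. By (2.2) and dominated convergence, $\rho^{(1)}$ is continuous at $0$. Thus $m(r)\to\rho^{(1)}(0)-\bar\mu$ as $r\to0$. At the other end, Proposition 3.1 gives $|m(\ell)|\le C\ell^{-2}$.

To compare consecutive scales, write
$$
m(r/2)-m(r)=\int\Phi_r\,(\varphi_{r/2}-\varphi_r),\qquad
\Phi_r(y)=\mathbb E\int(\varphi_{r/2}+\varphi_r)(x-y)\,\nu(dx).
$$
The function $\Phi_r$ is smooth. By Propositions 3.1 and 4.2, for every unit vector $e$ the function $t\mapsto\Phi_r(te)$ extends holomorphically to $|t|\le2\ell$, where it is bounded by $Cr^{-2}$. By Cauchy's estimates, on $B_r$ the function $\Phi_r$ differs from its second-order Taylor polynomial at $0$ by at most $Cr^{-2}(r/\ell)^3$.

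The function $\varphi_{r/2}-\varphi_r$ is orthogonal to polynomials of degree at most two and is bounded in $L^1$. Hence
$$
|m(r/2)-m(r)|\le Cr\ell^{-3}.
$$
Summing over $r=2^{-j}\ell$, $j\ge0$, gives $|\rho^{(1)}(0)-\bar\mu|\le C\ell^{-2}$. ∎

## 5. Proof of Theorems 1.1–1.3

Constants now depend on $V,\alpha,\beta_0,k,\Lambda$. The hypothesis $R\ge e^{C\beta}$ lets us assume that $R$ is large and that $\beta\le\log R$. If $S_{N,R}$ is nonempty, then $\pi\alpha R^2-1\le N$, so $N$ is large as well. In particular, the growth condition on $V$ makes all correlation functions finite.

For a bounded Borel function $f$, let $\rho_f^{(k)}$ be the correlation functions of the probability density proportional to $e^{\sum_jf(z_j)}p_N$, with $\rho_f^{(0)}=1$.

**Proposition 5.1.** *Let $\beta$, $R$ and $z_1,\dots,z_k$ be as in Theorem 1.2. If $|f|\le\Lambda$ and $[f]_{z_1,R}\le1/R$, then*
$$
\frac{\rho_f^{(k)}(z_1,\dots,z_k)}{\rho_f^{(k-1)}(z_2,\dots,z_k)}=\Big(1+O\Big(\frac\beta{\log R}\Big)\Big)e^{f(z_1)}N\varrho(z_1).\tag{5.1}
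$$

We deduce the theorems first.

*Proof of Theorem 1.2.* Take $f=0$ and multiply the $k$ successive ratios (5.1). ∎

*Proof of Theorem 1.3.* Apply (5.1) with $k=1$ to $sf$, $0\le s\le1$, at each point where $f\ne0$. This gives
$$
\frac d{ds}\log\mathbb E\,e^{s\sum_jf(z_j)}=\int f\rho_{sf}^{(1)}=N\int fe^{sf}\,d\mu_V+O\Big(\frac\beta{\log R}\Big)N\int|f|\,d\mu_V .
$$
Integrate over $s$. ∎

*Proof of Theorem 1.1.* Put $\delta=R^{-3/4}/\pi$ and $f_\pm=\pm\delta f/\sup|f|$. These functions satisfy the hypotheses of Theorem 1.3 with $R^{1/4}$ in place of $R$. Since $|e^{f_\pm}-1-f_\pm|\le\delta|f_\pm|$, the variables $X_\pm=\sum_jf_\pm(z_j)-N\int f_\pm\,d\mu_V$ satisfy
$$
\log\mathbb E\,e^{X_\pm}\le C_1\frac{\beta\delta M}{\log R}.
$$
By Markov's inequality,
$$
\mathbb P\Big(X_\pm>(C_1+1)\frac{\beta\delta M}{\log R}\Big)\le e^{-\beta\delta M/\log R}\le e^{-M/R}.
$$
Combining the two signs proves the theorem. ∎

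**5.1. Proof of Proposition 5.1.** We rewrite the conditioned plasma as a gas, and then compare it with a flat one.

*Rescaling.* Set $x=\sqrt N(z-z_1)$, and let $y_2,\dots,y_k$ be the images of $z_2,\dots,z_k$. Put
$$
\tilde\mu(x)=\varrho(z),\qquad\tilde\zeta(x)=N\max(\zeta_V(z),0),\qquad\tilde f(x)=f(z).
$$
Taking the maximum changes $\zeta_V$ only on a null set away from $S_V$. The left side of (5.1) is $N$ times the one-point function at $0$ of a system of $n=N-k+1$ particles. This system has pair factors $|x_i-x_j|^{2\beta}$ and one-particle weight
$$
\exp\big(2\beta(U^{\tilde\mu}-\tilde\zeta)(x)+\tilde f(x)\big)\prod_{l=2}^k|x-y_l|^{2\beta}.\tag{5.2}
$$

Choose $L=c\sqrt N$ so that $|\Delta\tilde\zeta|\le C$ on $B_{2L}$. Let $R_1=R^{1/4}$; then $4R_1\le L$. Because $z_1\in S_{N,R}$, we have $\tilde\zeta(0)=0$, and the set $\{\tilde\zeta\ne0\}\cap B_R$ has area at most $1/(\alpha R)$. In particular, every unit disk in $B_R$ contains a zero of $\tilde\zeta$. Harnack's inequality for nonnegative functions with bounded Laplacian gives
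$$
\sup_{B_{4R_1}}\tilde\zeta\le C,\qquad\text{and hence}\qquad\int_{B_{4R_1}}\tilde\zeta\le C/R.\tag{5.3}
$$

*Adjusting the background.* Let $\bar\mu=\varrho(z_1)+O(R^{-3})$ be the mean of $\tilde\mu$ over $B_{R/2}$, and set $\mu_1=(\tilde\mu-\bar\mu)\mathbf 1_{B_{R/2}}$. This function is bounded, has integral zero, and has $L^1$ norm at most $2/R$. Splitting the logarithmic kernel at distance $1/R$ gives
$$
|U^{\mu_1}|\le CR^{-1}\log R\tag{5.4}
$$
on $B_R$. By the maximum principle, (5.4) holds everywhere.

For $l\ge2$, the disk $B(y_l,\alpha^{-1/2})$ has $\tilde\mu$-mass at least $\pi-1/R>1$. Let $\mu_l$ be the restriction of $\tilde\mu$ to this disk, normalized to mass one. Then $\mu_l\le\tilde\mu$ and
$$
\big|U^{\mu_l}(x)+\log\langle x-y_l\rangle\big|\le C\langle x-y_l\rangle^{-1}.\tag{5.5}
$$
The supports of $\mu_1,\dots,\mu_k$ are disjoint. Define
$$
\mu=\tilde\mu-\sum_{l=1}^k\mu_l,\qquad
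\zeta=\tilde\zeta+\sum_{l=2}^k\log\frac{\langle x-y_l\rangle}{|x-y_l|},
$$
$$
g=\frac{\tilde f}\beta+2U^{\mu_1}+2\sum_{l=2}^k\big(U^{\mu_l}+\log\langle x-y_l\rangle\big).
$$
The weight (5.2) equals $\exp(2\beta(U^\mu-\zeta)+\beta g)$. The function $\mu$ is nonnegative and bounded, has integral $n$, and equals $\bar\mu$ on $B_{R/2}$. Also $\zeta\ge0$, $\Delta\zeta\le C$ on $B_{2L}$, and $|g|\le C$. So, for a suitable constant $A$, the system is a gas with $G=\sum_jg(x_j)$.

*Comparison with a flat gas.* Let $\xi=(g-2\zeta)\mathbf 1_{B_{4R_1}}$. By (5.3)–(5.5), the bound $|y_l|\ge R$, and the hypothesis on $f$,
$$
\sup|\xi|\le C,\qquad\int|\xi|\le CR^{-1/3},\qquad\beta\xi(0)=f(z_1)+O(\beta R^{-1}\log R).
$$
For $0\le s\le1$, replace $g$ by $g-s\xi$, and denote the correlation functions of the resulting gas by $\hat\rho_s^{(1)}$ and $\hat\rho_s^{(2)}$. After enlarging $A$, all these gases have $\kappa=2A$, and the one at $s=1$ is $R_1$-flat. Differentiation gives
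$$
\frac d{ds}\Big(e^{s\beta\xi(0)}\hat\rho_s^{(1)}(0)\Big)=-\beta e^{s\beta\xi(0)}\int\xi(y)\Big(\hat\rho_s^{(2)}(0,y)-\hat\rho_s^{(1)}(0)\,\hat\rho_s^{(1)}(y)\Big)dy .
$$
By Lemma 2.3, the right side is $O(e^{C_2\beta}R^{-1/3})$. This is $O(R^{-1/4})$ when $R\ge e^{12C_2\beta}$. Integrating in $s$ and applying Proposition 4.1 at $s=1$, we obtain
$$
\hat\rho_0^{(1)}(0)=e^{\beta\xi(0)}\Big(\bar\mu+O\Big(\frac\beta{\log R_1}\Big)\Big)+O(R^{-1/4})
=\Big(1+O\Big(\frac\beta{\log R}\Big)\Big)e^{f(z_1)}\varrho(z_1).
$$
This is (5.1). ∎
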